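\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title{The Euler characteristic of strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula for the rational Euler characteristic of every stratum of $k$-differentials, holomorphic or meromorphic. For strata without poles we determine the large genus asymptotics of the rational and the integral Euler characteristic, and deduce that the rational cohomology of such a stratum has total dimension $g^{2g}e^{O(g)}$.
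\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an integer and let $m=(m_1,\dots,m_n)$ be a vector of integers with sum $k(2g-2)$. The \emph{projectivized stratum of $k$-differentials} of type $m$ is the closed substack
\[
\PP^k_g(m)=\Big\{(C,p_1,\dots,p_n)\in\M_{g,n}\ :\ \omega_C^{\otimes k}\cong\OO_C\big(\textstyle\sum_i m_ip_i\big)\Big\}
\]
of the moduli space of smooth pointed curves. For $k=1$ and $k=2$ these spaces parametrize translation and half-translation surfaces up to rotation and scaling, and they are the basic objects of Teichm\"uller dynamics. For $k=0$ they are Hurwitz spaces of rational functions. In algebraic geometry they appear, for all $k$, as the interiors of double ramification loci.

The connected components of the strata of holomorphic abelian differentials were classified by Kontsevich and Zorich \cite{KZ}, and the large genus behavior of their volumes is known \cite{Ag}. Much less is known about their cohomology. The tautological ring of a stratum without poles is generated by one class \cite{Ch}. Chen, Devkota, Grushevsky and M\"oller \cite{CDGM} recently used the boundary of a compactification to construct non-tautological classes, with lower bounds on their number that come from the growth of the partition function.

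For $\M_g$, the first evidence of a large amount of cohomology came from Harer and Zagier's computation of the Euler characteristic \cite{HZ}. In this paper we carry out the corresponding computation for strata. Two numbers are involved. The \emph{rational} (or orbifold) Euler characteristic $\chi$ weights each point by the inverse of the order of its automorphism group. The \emph{integral} Euler characteristic $e$ is the alternating sum of the rational Betti numbers.

Costantini, M\"oller and Zachhuber \cite{CMZ} expressed $\chi$ for $k=1$ as a sum of intersection numbers over level graphs, which they evaluated by computer in low genus. This was extended to higher $k$ in \cite{CMS}. Costantini, Sauvaget and Schmitt \cite{CSS} obtained a formula for the minimal strata $\PP^1_g(2g-2)$, and proposed on numerical evidence that these numbers are negative and have size $(2g-1)!$ up to powers of $g$. The genus one case was treated by Battistella and Nabijou \cite{BN}. To our knowledge, a closed formula for general strata, the sign and growth rate of $\chi$, and the growth rate of the Betti numbers have all remained open.

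Throughout the paper we assume $n\geq1$ and $2g-2+n>0$, and write
\[
N=2g-2+n,\qquad a_i=m_i+k,\qquad S(z)=\frac{\sinh(z/2)}{z/2}.
\]
The operator $[z^j]$ extracts the coefficient of $z^j$.

\begin{theorem}\label{thm:formula}
For every $k\in\Z$ and every $m\in\Z^n$ with sum $k(2g-2)$,
\[
\chi\big(\PP^k_g(m)\big)=(-1)^{n+1}(N-1)!\;[z^{2g}]\,\frac{S(a_1z)\cdots S(a_nz)}{S(z)^2\,S(kz)^{N}}.
\]
\end{theorem}

For $k=0$ and $m=0$ this is the Harer--Zagier formula for $\chi(\M_{g,n})$. Similar products of the series $S$ occur in the $\psi$-class integrals of \cite{BSSZ,CSS}. Our proof, given in Section~\ref{sec:formula}, uses neither intersection theory nor a compactification. It reduces $k$ to $k-1$ by the Riemann--Roch theorem, and treats $k=0$ with characters of symmetric groups. Some values are listed in Appendix~\ref{sec:table}.

Define the Gregory numbers $\gamma_j$ by $x/\log(1+x)=\sum_j\gamma_jx^j$.

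\begin{corollary}\label{cor:sign}
If all $m_i\geq0$, then $\chi(\PP^1_g(m))$ is nonzero and its sign is $(-1)^N$, where $N$ is the dimension of the stratum. For the minimal stratum,
\[
\chi\big(\PP^1_g(2g-2)\big)=-\frac{2\,(2g-2)!}{2g-1}\,\gamma_{2g+1}<0 .
\]
\end{corollary}

Sections~\ref{sec:asy} and~\ref{sec:graphs} prove the following asymptotic statement.

\begin{theorem}\label{thm:asy}
Fix $k\geq1$. As $g\to\infty$, uniformly over all $m$ with positive entries,
\[
e\big(\PP^k_g(m)\big)\sim\chi\big(\PP^k_g(m)\big)\sim
\begin{cases}
(-1)^n\,\dfrac{2\,(N-2)!}{a_1\cdots a_n\,\log^2N}&\text{if }k=1,\\[3ex]
(-1)^{n+1}\,\dfrac{2\,k^N\,(N-1)!}{\Gamma(1-\frac1k)\,a_1\cdots a_n\,N^{1/k}\log N}&\text{if }k\geq2.
\end{cases}
\]
\end{theorem}

In particular $\chi(\PP^1_g(2g-2))\sim-2(2g-1)!/((2g-1)^3\log^2g)$. Together with Corollary~\ref{cor:sign}, this confirms and sharpens the prediction of \cite{CSS}.

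Let $\overline\PP^k_g(m)$ be the stratum with unlabeled zeros, and let $\mathcal H^k_g(m)$ be the $\C^*$-bundle over it whose points are the differentials themselves.

\begin{corollary}\label{cor:betti}
Fix $k\geq1$. Uniformly over all $m$ with positive entries, the rational cohomology of each of $\overline\PP^k_g(m)$ and $\mathcal H^k_g(m)$ has total dimension $g^{2g}e^{O(g)}$ as $g\to\infty$. If $n+1$ is even and $k=1$, the odd-degree cohomology of $\overline\PP^k_g(m)$ alone has this size.
\end{corollary}

So almost all of the cohomology is non-tautological. We do not determine the degrees in which it lies, and we do not separate the two spin components of a stratum that has them.

The passage from $\chi$ to $e$ follows the strategy of Borinsky and Vogtmann \cite{BV2}. They write $e(\Out(F_n))$, by Brown's formula \cite{Br}, as a sum over graphs together with automorphisms. The identity automorphisms contribute the rational Euler characteristic, whose asymptotics they had found in \cite{BV1}, and the other terms are estimated against it. We do the same with the Delaunay graphs of flat surfaces. In their setting, automorphisms that move only a few edges change the leading term by a factor $e^{-1/4}$. A nontrivial automorphism of a ribbon graph moves every half-edge, which is why our limiting ratio is $1$.

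\section{A closed formula for $\chi$}\label{sec:formula}

\subsection{The rational Euler characteristic}

Let $X$ be a separated Deligne--Mumford stack of finite type over $\C$. Let $X_j$ be the locus in its coarse space where the automorphism group has order $j$, and let $\chi_c$ denote the compactly supported Euler characteristic. Then
\[
\chi(X)=\sum_j\frac{\chi_c(X_j)}{j},\qquad e(X)=\sum_j\chi_c(X_j).
\]
We use the standard fact that $\chi$ can be computed fiberwise (see \cite{Jo}). If $X\to Y$ is a morphism of such stacks, and $Y$ is a finite disjoint union of constructible sets $Y_i$ such that every fiber over $Y_i$ has rational Euler characteristic $c_i$, then $\chi(X)=\sum_ic_i\,\chi(Y_i)$.

Write $\Phi^k_g(m)$ for the right hand side of Theorem~\ref{thm:formula}.

\begin{lemma}\label{lem:reduce}
The identity $\chi(\PP^k_g(m))=\Phi^k_g(m)$ holds if $g=0$. In general it holds for $(k,m)$ if and only if it holds for $(-k,-m)$, and if and only if it holds for $(k,(m,0))$.
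\end{lemma}

\begin{proof}
If $g=0$ the stratum is $\M_{0,n}$, and both sides equal $(-1)^{n+1}(n-3)!$. Changing the signs of $k$ and $m$ changes neither side, because $S$ is even. Forgetting the last point gives a map $\PP^k_g(m,0)\to\PP^k_g(m)$ whose fibers are $n$-punctured curves, so appending $0$ multiplies $\chi$ by $-N$. It also multiplies $\Phi^k_g$ by $-N$, since the two new factors $S(kz)$ cancel.
\end{proof}

From now on we assume $g\geq1$.

\subsection{Rational functions}

We begin with $k=0$. Let $\mathsf p=(\mathsf p_1,\mathsf p_2,\dots)$ be the power sum symmetric functions and $s_\lambda(\mathsf p)$ the Schur functions. For a permutation $\sigma\in\SG_d$, let $\mathsf p_\sigma$ be the product of the $\mathsf p_j$ over its cycle lengths $j$, and let $|\sigma|$ be $d$ minus its number of cycles. The \emph{content} $c(\square)$ of a box in a Young diagram is its column number minus its row number. Put $\varsigma(z)=2\sinh(z/2)=zS(z)$.

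We need two known facts. The first, due to Jucys \cite{Ju}, is that the central element $\sum_{\tau\in\SG_d}t^{|\tau|}\tau$ acts on the irreducible representation $\lambda$ by $\prod_{\square\in\lambda}(1+t\,c(\square))$. The second is that the operator
\[
\mathcal E=[x^0]\exp\Big(\sum_{j\geq1}\frac{\varsigma(jz)}{j}\,\mathsf p_jx^j\Big)\exp\Big(\sum_{j\geq1}\varsigma(jz)\,x^{-j}\frac{\partial}{\partial\mathsf p_j}\Big)
\]
satisfies
\begin{equation}\label{eq:vertex}
\mathcal E s_\lambda=\Big(1+\varsigma(z)^2\sum_{\square\in\lambda}e^{c(\square)z}\Big)s_\lambda .
\end{equation}
This is due to Lascoux and Thibon \cite{LT}. It is the bosonic form of the operator $\mathcal E_0(z)$ in \cite[Section~2]{OP}.

\begin{proposition}\label{prop:zero}
Theorem~\ref{thm:formula} holds for $k=0$.
\end{proposition}

\begin{proof}
If $m=0$, then $[z^{2g}]S(z)^{-2}=-(2g-1)B_{2g}/(2g)!$ turns the statement into the formula
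\[
\chi(\M_{g,n})=(-1)^n(2g-3+n)!\,\frac{(2g-1)B_{2g}}{(2g)!}
\]
of \cite{HZ}, where $B_{2g}$ is the Bernoulli number. Otherwise, by Lemma~\ref{lem:reduce}, we may assume that no $m_i$ is zero. Let $\mu$ be the partition formed by the positive $m_i$, and $\nu$ the partition formed by the absolute values of the negative ones.

A point of $\PP^0_g(m)$ carries a function $f$ with divisor $\sum m_ip_i$, unique up to a scalar. By the Riemann--Hurwitz formula the total ramification of $f$ over $\C^*$ is $N$. So $f$ has $r$ branch points in $\C^*$ for some $1\leq r\leq N$.

Fix $r$. Ordering the branch points gives a cover of degree $r!$ of the corresponding locus. Scaling $f$ so that the first branch point is $1$ maps this cover to $\M_{0,r+2}$. Each fiber of this map is the groupoid of connected genus $g$ covers of $\mathbb P^1$ with labeled zeros and poles of the given orders, branched over exactly $r$ given points of $\C^*$. Let $c_r$ be the number of these covers, each weighted by the inverse of its number of automorphisms. Since $\chi(\M_{0,r+2})=(-1)^{r-1}(r-1)!$, we get
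\begin{equation}\label{eq:derivative}
\chi(\PP^0_g(m))=\sum_{r=1}^N\frac{(-1)^{r-1}}{r}\,c_r=\frac{\dd}{\dd s}\Big|_{s=0}\ \sum_{r=1}^N\binom sr c_r .
\end{equation}

For an integer $s\geq0$, the last sum counts the covers whose branch points in $\C^*$ lie in a given set of size $s$. Let $\mathsf p'$ be a second set of variables. By Frobenius' formula and the theorem of Jucys, the generating function for such covers, not necessarily connected, is
\[
Z(s)=\sum_{d\geq0}\frac1{d!}\sum_{\sigma,\tau_1,\dots,\tau_s\in\SG_d}t^{\sum|\tau_j|}\,\mathsf p_\sigma\,\mathsf p'_{\sigma\tau_1\cdots\tau_s}
=\sum_\lambda s_\lambda(\mathsf p)s_\lambda(\mathsf p')\prod_{\square\in\lambda}(1+t\,c(\square))^s .
\]
The connected covers are counted by $\log Z(s)$. Let $\langle\,\cdot\,\rangle$ denote the operation of differentiating once with respect to $\mathsf p_{\mu_i}$ for each part of $\mu$ and once with respect to $\mathsf p'_{\nu_j}$ for each part of $\nu$, and then setting $\mathsf p=\mathsf p'=0$. This accounts for the labels, so
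\[
\sum_r\binom src_r=[t^N]\,\big\langle\log Z(s)\big\rangle .
\]
The Schur function expression for $Z(s)$ makes both sides polynomials in $s$. Differentiating at $s=0$ and using
\[
[t^N]\log(1+tc)=(-1)^{N-1}(N-1)!\,[z^N]e^{cz},
\]
we obtain from Eqs.~\eqref{eq:derivative} and~\eqref{eq:vertex}
\[
\chi(\PP^0_g(m))=(-1)^{N-1}(N-1)!\,[z^N]\,\frac1{\varsigma(z)^2}\Big\langle\frac{\mathcal EZ(0)}{Z(0)}-1\Big\rangle .
\]
The Cauchy identity says that $Z(0)=\exp(\sum_j\mathsf p_j\mathsf p'_j/j)$. Hence
\[
\frac{\mathcal EZ(0)}{Z(0)}=[x^0]\exp\Big(\sum_{j\geq1}\frac{\varsigma(jz)}j\big(\mathsf p_jx^j+\mathsf p'_jx^{-j}\big)\Big).
\]
As $|\mu|=|\nu|$, applying $\langle\,\cdot\,\rangle$ to this gives $z^n\prod_iS(m_iz)$. The statement follows because $N-n+2=2g$.
\end{proof}

\subsection{A recursion in $k$}

Next we express a stratum of $k$-differentials through strata of $(1-k)$-differentials. Write $-m-1$ for the vector $(-m_1-1,\dots,-m_n-1)$.

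\begin{proposition}\label{prop:recursion}
If $n\geq2$, then
\[
(-1)^n\chi\big(\PP^k_g(m)\big)=\sum_{r=1}^N\frac1{r!}\sum_{\substack{q_1,\dots,q_r\geq1\\ q_1+\dots+q_r=N}}\chi\big(\PP^{1-k}_g(-m-1,q_1,\dots,q_r)\big).
\]
\end{proposition}

\begin{proof}
For a point $(C,p_1,\dots,p_n)$ of $\M_{g,n}$, consider the line bundle
\[
L=\omega_C^{\otimes(1-k)}\Big(\sum_i(m_i+1)p_i\Big),
\]
which has degree $N$. Let $\mathcal F\to\M_{g,n}$ be the stack of pointed curves together with an effective divisor $D$ that avoids the $p_i$ and satisfies $\OO_C(D)\cong L$. We compute $\chi(\mathcal F)$ in two ways.

First stratify $\mathcal F$ by the number $r$ of points in the support of $D$. Ordering these points gives a cover of degree $r!$. This cover is the disjoint union of the strata $\PP^{1-k}_g(-m-1,q)$, where $q$ records the multiplicities of $D$. So $\chi(\mathcal F)$ equals the right hand side of the statement.

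Now consider a fiber of $\mathcal F\to\M_{g,n}$. It consists of the points of $\mathbb PH^0(C,L)$ represented by sections that vanish at no $p_i$. The projectivization of a vector space of dimension $h$ has Euler characteristic $h$. By inclusion and exclusion, the fiber has Euler characteristic
\[
\sum_{I\subset\{1,\dots,n\}}(-1)^{|I|}\,h^0\Big(L\big(-\textstyle\sum_{i\in I}p_i\big)\Big).
\]
If $|I|<n$, the bundle in the sum has degree at least $2g-1$, so $h^0=g-1+n-|I|$. If $|I|=n$, Riemann--Roch gives
\[
h^0=g-1+h^0\Big(\omega_C^{\otimes k}\big(-\textstyle\sum_i m_ip_i\big)\Big).
\]
The last bundle has degree zero, so its $h^0$ is $1$ on $\PP^k_g(m)$ and $0$ elsewhere. Since $n\geq2$, we have $\sum_I(-1)^{|I|}(g-1+n-|I|)=0$. The fiber therefore has Euler characteristic $(-1)^n$ over $\PP^k_g(m)$ and $0$ over its complement.
\end{proof}

To solve the recursion we need one coefficient of the series
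\[
A(u,z)=\sum_{q\geq0}S\big((q+1-k)z\big)\,u^q .
\]

\begin{lemma}\label{lem:coefficient}
$[u^N]A(u,z)^{-N}\equiv(-1)^NS(kz)^{-N}\pmod{z^{N+1}}$.
\end{lemma}

\begin{proof}
The coefficient of $z^{2j}$ in $A$ is $[z^{2j}]S(z)$ times the rational function
\[
\Big(u\frac{\partial}{\partial u}+1-k\Big)^{2j}\frac1{1-u}.
\]
The only pole of this function is at $u=1$ and has order at most $2j+1$. At infinity $1/(1-u)=-u^{-1}-u^{-2}-\cdots$, so the function is $-k^{2j}u^{-1}+O(u^{-2})$ there.

Call a series $1+\sum_{j\geq1}A_j(u)z^{2j}$ \emph{tame} if each $A_j$ is a polynomial of degree at most $2j$ in $1/(1-u)$. We have just shown that $(1-u)A$ is tame and takes the value $S(kz)$ at $u=\infty$. Tame series form a group under multiplication. Hence
\[
A^{-N}=(1-u)^N\Big(1+\sum_{j\geq1}\widetilde A_j(u)z^{2j}\Big),
\]
where the series in parentheses is tame and takes the value $S(kz)^{-N}$ at $u=\infty$. For $2j\leq N$ the product $(1-u)^N\widetilde A_j(u)$ is a polynomial of degree at most $N$, and its coefficient of $u^N$ is $(-1)^N\widetilde A_j(\infty)$.
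\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
We use induction on $|k|$, starting from Proposition~\ref{prop:zero}. By Lemma~\ref{lem:reduce} we may assume $k\geq1$ and $n\geq2$. Put $k'=1-k$, so that $|k'|<k$.

For the stratum $\PP^{k'}_g(-m-1,q)$, the number $N$ is replaced by $N+r$, and the numbers $a_i$ are replaced by $-a_1,\dots,-a_n,q_1+k',\dots,q_r+k'$. By induction, the right hand side of Proposition~\ref{prop:recursion} is
\[
(-1)^{n+1}(N-1)!\,[z^{2g}u^N]\,\frac{\prod_iS(a_iz)}{S(z)^2}\sum_{r\geq0}(-1)^r\binom{N+r-1}r\frac{\big(A(u,z)-S(k'z)\big)^r}{S(k'z)^{N+r}} .
\]
Here the added terms with $r=0$ and $r>N$ do not contribute to the coefficient of $u^N$. The sum over $r$ equals $A(u,z)^{-N}$. Since $n\geq2$ we have $2g\leq N$, so Lemma~\ref{lem:coefficient} shows that the whole expression is $(-1)^N\Phi^k_g(m)$. As $N\equiv n\pmod2$, this completes the induction.
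\end{proof}

\section{Asymptotic behavior of $\chi$}\label{sec:asy}

In this section $k\geq1$ and all $m_i\geq0$. We first turn Theorem~\ref{thm:formula} into a real integral, and then estimate the integral.

\subsection{An integral representation}

Put $\zeta=e^{-i\pi/k}$, and for $0\leq v\leq1$ define
\[
Q(v)=\frac{\prod_i\big(1-\zeta^{a_i}v^{a_i/k}\big)}{(1-\zeta v^{1/k})^2\,(1+v)^N}.
\]

\begin{proposition}\label{prop:integral}
We have
\[
\chi(\PP^k_g(m))=(-1)^{n+1}\frac{k^N(N-1)!}{a_1\cdots a_n}\,R,
\qquad\text{where}\qquad
R=-\frac2\pi\,\im\int_0^1\frac{\zeta\,v^{1/k-1}\,Q(v)}{\log(1/v)+i\pi}\,\dd v .
\]
\end{proposition}

\begin{proof}
Let
\[
W(s)=\frac{\prod_i\varsigma(a_is/k)}{\varsigma(s/k)^2\,\varsigma(s)^N}.
\]
The quotient in Theorem~\ref{thm:formula} equals $k^N(a_1\cdots a_n)^{-1}z^{2g}\,W(kz)$. So the first formula holds if $R$ is the residue of $W(s)/s$ at $s=0$.

The function $W$ is even and is real on the real axis. Its only pole in the strip $|\im s|\leq\pi$ is at $0$. Since $\sum a_i=kN$, it is $O(e^{-|\re s|/k})$ at the two ends of the strip. We may therefore compute the residue by integrating along the boundary of the strip. The two symmetries of $W$ reduce this to a half-line:
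\[
R=-\frac2\pi\,\im\int_0^\infty\frac{W(x+i\pi)}{x+i\pi}\,\dd x .
\]
Substitute $v=e^{-x}$. From $\varsigma(s)=e^{s/2}(1-e^{-s})$ and $\sum a_i=kN$ we find $W(x+i\pi)=\zeta v^{1/k}Q(v)$.
\end{proof}

For $k=1$ we have $\zeta=-1$ and $Q$ is real, so the proposition reads
\begin{equation}\label{eq:positive}
\chi(\PP^1_g(m))=(-1)^n\,\frac{2\,(N-1)!}{a_1\cdots a_n}\int_0^1\frac{\prod_i\big(1-(-v)^{a_i}\big)}{(1+v)^{N+2}}\,\frac{\dd v}{\pi^2+\log^2v}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:sign}]
The integrand in Eq.~\eqref{eq:positive} is positive on $(0,1)$, which gives the sign. For the minimal stratum $a_1=N=2g-1$, so the numerator is $1+v^N$. Substituting $v\mapsto1/v$ in the term with $v^N$ turns the integral into
\[
\int_0^\infty\frac{\dd v}{(1+v)^{2g+1}(\pi^2+\log^2v)}.
\]
Schr\"oder's formula \cite{Sc} states that this integral, with any exponent $j\geq2$ in place of $2g+1$, equals $(-1)^{j-1}\gamma_j$.
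\end{proof}

\subsection{Estimating the integral}

\begin{lemma}\label{lem:Q}
Suppose that all $m_i\geq1$. There are constants $c,C>0$ depending only on $k$ such that $|Q(v)|\leq Ce^{-cNv}$ for $0\leq v\leq1$. Moreover, for fixed $y>0$, we have $Q(y/N)\to e^{-y}$ along any sequence of strata with $g\to\infty$.
\end{lemma}

\begin{proof}
Put $\alpha_i=a_i/k$ and $\alpha=1+1/k$. Then $\alpha_i\geq\alpha$ and $\sum\alpha_i=N$. The function
\[
\frac1v\log\frac{(1+v^\alpha)^{1/\alpha}}{1+v}
\]
is continuous and negative on $(0,1]$, and tends to $-1$ as $v\to0$. So it is at most $-c$ for some $c>0$. By monotonicity of $\ell^p$-norms,
\[
(1+v^{\alpha_i})^{1/\alpha_i}\leq(1+v^\alpha)^{1/\alpha}\leq(1+v)e^{-cv}.
\]
Raise this to the power $\alpha_i$ and multiply over $i$. Since $|1-\zeta v^{1/k}|$ is bounded away from zero, we get the first claim.

For the second claim, note that $n\leq N$. So for $N>y$ we have $\sum_i(y/N)^{\alpha_i}\leq N(y/N)^\alpha$, which tends to $0$. Hence the numerator of $Q(y/N)$ tends to $1$, while the denominator tends to $e^y$.
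\end{proof}

\begin{proposition}\label{prop:chiasy}
The asymptotic formulas of Theorem~\ref{thm:asy} hold for $\chi(\PP^k_g(m))$.
\end{proposition}

\begin{proof}
It is enough to prove them along an arbitrary sequence of strata with $g\to\infty$. Substitute $v=y/N$ in Proposition~\ref{prop:integral}. The ratio
\[
\rho_N(y)=\frac{\log N}{\log(N/y)+i\pi}
\]
tends to $1$ for fixed $y$, and $|\rho_N(y)|\leq1+|\log y|/\pi$. By Lemma~\ref{lem:Q} we may apply dominated convergence. For $k\geq2$ we get
\[
R\,N^{1/k}\log N=-\frac2\pi\,\im\int_0^N\zeta\,y^{1/k-1}Q(y/N)\rho_N(y)\,\dd y
\ \longrightarrow\ \frac2\pi\sin\Big(\frac\pi k\Big)\Gamma\Big(\frac1k\Big)=\frac2{\Gamma(1-\frac1k)}.
\]
For $k=1$, Eq.~\eqref{eq:positive} gives
\[
R\,N\log^2N=-2\int_0^NQ(y/N)\,|\rho_N(y)|^2\,\dd y\ \longrightarrow\ -2.\qedhere
\]
\end{proof}

\section{Asymptotic behavior of $e$}\label{sec:graphs}

In this section $k\geq1$ is fixed, $g\geq2$, and all $m_i\geq1$. Thus $n\leq k(2g-2)$ and $N=O(g)$. The letter $C$ denotes constants that depend only on $k$.

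Let $\Lambda\leq\SG_n$ be any group of permutations that preserve $m$, and let $\PP$ be the quotient stack $\PP^k_g(m)/\Lambda$. Then $\chi(\PP)=\chi(\PP^k_g(m))/|\Lambda|$. We write $b(X)$ for the total dimension of $H^*(X;\Q)$, and $b_c(X)$ for that of $H^*_c(X;\Q)$. Strata are smooth \cite{Ve,BCGGM}, so $b(\PP)=b_c(\PP)$ by Poincar\'e duality.

We will write $e(\PP)$ as a sum over ribbon graphs and their automorphisms. Each term turns out to be at most $C^g$. There are $g^{2g}e^{O(g)}$ or fewer graphs, but at most $g^ge^{O(g)}$ of them have a nontrivial automorphism.

\subsection{Delaunay graphs}

A $k$-differential $\eta$ with divisor $\sum m_ip_i$ defines a flat metric $|\eta|^{2/k}$. This metric has cone angle $2\pi a_i/k$ at $p_i$, and its rotational holonomy consists of $k$-th roots of unity. In this way $\PP$ is the moduli space of such metrics up to scaling \cite{Ve,BCGGM}. An automorphism of a point of $\PP$ multiplies $\eta$ by a root of unity, so the automorphisms are orientation-preserving isometries.

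Such a surface has a unique \emph{Delaunay decomposition} \cite{MS,Ve,BS}. This is the decomposition into convex polygons inscribed in circles, with vertex set $\{p_1,\dots,p_n\}$, in which the two inscribed angles opposite to each edge have sum less than $\pi$. Its edges form a ribbon graph $G$ of genus $g$ with $n$ vertices. All faces have at least three sides, so Euler's formula shows that the number $E$ of edges is at most $3N$.

We regard $G$ as \emph{decorated} by a $\Lambda$-orbit of labelings of its vertices. Let $\Aut(G)$ be the group of ribbon graph automorphisms that preserve the decoration. Let $X_G$ be the space of metrics as above, up to scaling, whose Delaunay graph is identified with $G$. A convex inscribed polygon is determined by its side lengths. So $X_G$ is a set of edge length vectors up to scaling, and $\Aut(G)$ acts on it by permuting the coordinates. We will see in the proof of Lemma~\ref{lem:cell} that $X_G$ is semialgebraic.

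\begin{proposition}\label{prop:sum}
With sums over isomorphism classes of decorated ribbon graphs,
\[
e(\PP)=\sum_{[G]}\frac1{|\Aut(G)|}\sum_{\alpha\in\Aut(G)}\chi_c(X_G^\alpha),\qquad
\chi(\PP)=\sum_{[G]}\frac{\chi_c(X_G)}{|\Aut(G)|},\qquad
b(\PP)\leq\sum_{[G]}b_c(X_G).
\]
\end{proposition}

\begin{proof}
Every edge of the Delaunay decomposition persists under small deformations of the surface. So the locus of surfaces with at least $E$ edges is open, and on the locus with exactly $E$ edges the graph is locally constant. The part of the coarse space with graph $G$ is $X_G/\Aut(G)$. The stabilizer of a point of $X_G$ is the automorphism group of the corresponding point of $\PP$.

Now apply the long exact sequences in compactly supported cohomology to the filtration by $E$. They give $e(\PP)=\sum\chi_c(X_G/\Aut(G))$ and $b_c(\PP)\leq\sum b_c(X_G/\Aut(G))$. The first formula follows from Burnside's formula for the Euler characteristic of a finite quotient. The inequality follows because the rational cohomology of a finite quotient is the space of invariants.

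For the second formula, apply the same filtration to the locus of points with exactly $j$ automorphisms. Over this locus, $X_G\to X_G/\Aut(G)$ has fibers of size $|\Aut(G)|/j$. Divide by $j$ and sum over $j$.
\end{proof}

\subsection{The contribution of a single graph}

Milnor's theorem \cite{Mi} states that a subset of $\R^D$ defined by any number of polynomial equations of degree at most $\delta$ has total Betti number at most $\delta(2\delta-1)^{D-1}$. We need a version with compact supports.

\begin{lemma}\label{lem:milnor}
Let $\delta\geq2$, and let $Z$ be a union of connected components of a subset of $\R^D$ defined by equations of degree at most $\delta$. Then $b_c(Z)\leq2\delta(2\delta-1)^D$.
\end{lemma}

\begin{proof}
Let $B$ be a closed ball about the origin of sufficiently large radius $\varrho$. By the conic structure of semialgebraic sets at infinity, $H^*_c(Z)\cong H^*(Z\cap B,Z\cap\partial B)$. The set $Z\cap B$ is the quotient by an involution of
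\[
Z'=\{(x,y)\in Z\times\R:|x|^2+y^2=\varrho^2\}.
\]
Hence $b_c(Z)\leq b(Z')+b(Z\cap\partial B)$. Both $Z'$ and $Z\cap\partial B$ are unions of components of sets to which Milnor's theorem applies.
\end{proof}

\begin{lemma}\label{lem:cell}
For every decorated graph $G$ and every $\alpha\in\Aut(G)$ we have $b_c(X_G^\alpha)\leq C^g$.
\end{lemma}

\begin{proof}
View each half-edge $h$ of $G$ as an oriented side of the face on its left. Let $h^+$ be the next side of that face, and $\bar h$ the same edge with the opposite orientation. Choosing a $k$-th root of $\eta$ on each face assigns a vector $v_h\in\C$ to each $h$. We fix one half-edge $h_0$, and scale $\eta$ and choose its root so that $v_{h_0}=1$. The resulting vectors satisfy the following conditions.
\begin{enumerate}
\item The vectors around each face have sum zero, $\im(\overline{v_h}\,v_{h^+})>0$ for all $h$, and the endpoints of any three consecutive sides lie on a circle.
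\item $(-v_{\bar h})^k=v_h^k$ for all $h$.
\item $\cot\theta_h+\cot\theta_{\bar h}>0$ for all $h$, where $\theta_h$ is the inscribed angle opposite to $h$, so that
\[
\cot\theta_h=\frac{\re\big(\overline{v_{h^+}}\,(v_h+v_{h^+})\big)}{\im(\overline{v_h}\,v_{h^+})}.
\]
\item The boundary of each face has turning number one, and the cone angle at the vertex labeled $i$ is $2\pi a_i/k$.
\end{enumerate}
Conversely, vectors with these properties define convex inscribed polygons that glue to a point of $X_G$. This point is fixed by $\alpha$ if and only if
\begin{enumerate}
\item[(5)] $|v_{\alpha h}|^2=|v_h|^2$ for all $h$.
\end{enumerate}
So $X^\alpha_G$ is the quotient of the set defined by $v_{h_0}=1$ and (1)--(5) by the finite group that changes the $k$-th roots on the faces not containing $h_0$.

After clearing the positive denominators in (3), conditions (1), (2), (3) and (5) involve $4E$ real variables. They consist of equations of degree at most $\max(4,k)$ and at most $4E$ strict inequalities of degree at most $4$. Condition (4) selects a union of connected components, because turning numbers and cone angles are continuous and take values in discrete sets.

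Replace each inequality $P>0$ by an equation $w^2P=1$ in a new variable $w$. This presents $X_G^\alpha$ as a finite quotient of a set $Z$ as in Lemma~\ref{lem:milnor}, with $D\leq8E\leq24N$ and $\delta=\max(6,k)$. Hence $b_c(X_G^\alpha)\leq b_c(Z)\leq C^g$.
\end{proof}

\subsection{Counting graphs with automorphisms}

The graphs in this subsection are connected and undecorated, and are counted up to isomorphism.

\begin{lemma}\label{lem:count}
There are at most $81^E(4h)^{2h}$ ribbon graphs of genus $h$ with $E$ edges, where $0^0=1$.
\end{lemma}

\begin{proof}
Delete the edges dual to a spanning tree of the dual graph. This leaves a ribbon graph $G_0$ of genus $h$ with one face, and the deleted edges are disjoint chords of that face. Walk around the face, writing an opening or closing bracket for each end of a chord and a star for each side of an edge of $G_0$. The result is a word of length $2E$ in three letters. It determines the original graph from $G_0$ and the starting corner, and it also determines the number of edges of $G_0$.

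Now choose a spanning tree of $G_0$ and walk around it from the same corner. Write brackets for the two sides of each edge of the tree, and a star for each of the $4h$ remaining half-edges. This word has length at most $2E$. Together with a matching of the stars it determines $G_0$. So the number of graphs is at most $3^{2E}\cdot3^{2E}\cdot(4h-1)!!$.
\end{proof}

\begin{lemma}\label{lem:symmetric}
At most $C^gg^g$ ribbon graphs of genus $g$ with at most $3N$ edges have a nontrivial automorphism.
\end{lemma}

\begin{proof}
Such a graph has an automorphism $\alpha$ of prime order $p$. Let $H$ be the set of half-edges, $\sigma$ the permutation of $H$ that rotates around the vertices, and $\iota$ the involution that reverses edges. These two permutations generate a transitive group and commute with $\alpha$. So $\alpha$ acts freely on $H$, and $p$ divides $2E$.

Insert a vertex of a second color in the middle of each edge. The quotient by $\alpha$ is then a two-colored ribbon graph with edge set $H/\alpha$, of size $2E/p\leq E$. By the Riemann--Hurwitz formula its genus $h$ is at most $(g+1)/2$. By Lemma~\ref{lem:count}, for given $E$, $p$ and $h$ there are at most $2\cdot81^E(2g+2)^{g+1}$ such quotients.

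Identify $H$ with $(H/\alpha)\times\Z/p$. Each of $\sigma$ and $\iota$ is determined by the quotient graph and a function $H/\alpha\to\Z/p$. The number of pairs of such functions is $p^{4E/p}\leq5^E$. Summing over $E\leq3N$, over $p$ and over $h$ gives the bound.
\end{proof}

\subsection{Proofs of the asymptotic statements}

\begin{proposition}\label{prop:compare}
Uniformly in $m$ and $\Lambda$, as $g\to\infty$,
\[
\frac{e(\PP)}{\chi(\PP)}=1+O\big(C^gg^{-g}\big)\qquad\text{and}\qquad b(\PP)=\frac{n!}{|\Lambda|}\,g^{2g}e^{O(g)} .
\]
\end{proposition}

\begin{proof}
A ribbon graph with $n$ vertices has at most $n!/|\Lambda|$ decorations. By Proposition~\ref{prop:sum}, the difference $e(\PP)-\chi(\PP)$ is the sum of the terms with $\alpha\neq\mathrm{id}$. Lemmas~\ref{lem:cell}, \ref{lem:count} and~\ref{lem:symmetric} therefore give
\[
|e(\PP)-\chi(\PP)|\leq\frac{n!}{|\Lambda|}\,C^gg^g\qquad\text{and}\qquad b(\PP)\leq\frac{n!}{|\Lambda|}\,C^gg^{2g}.
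\]
In the other direction, we have
\[
\frac{k^N}{a_1\cdots a_n}=\frac{k^{2g-2}}{\prod_i(1+m_i/k)}\geq e^{-(2g-2)}\qquad\text{and}\qquad N!\geq(2g-2)!\,n!\,.
\]
So Proposition~\ref{prop:chiasy} shows that $|\chi(\PP)|\geq(n!/|\Lambda|)\,C^{-g}g^{2g}$ for large $g$. This proves the first statement. The second follows from $b(\PP)\geq|e(\PP)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asy}]
Combine Proposition~\ref{prop:chiasy} with Proposition~\ref{prop:compare} for the trivial group $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
Take $\Lambda$ to be the full stabilizer of $m$, so that $\PP=\overline\PP^k_g(m)$. Then $n!/|\Lambda|$ is the number of distinct orderings of $m$. Each ordering is a composition of $k(2g-2)$, so this number is $e^{O(g)}$. Proposition~\ref{prop:compare} now gives $b(\PP)=g^{2g}e^{O(g)}$, and its proof gives the same estimate for $|e(\PP)|$. If $k=1$, $n$ is odd and $g$ is large, then $e(\PP)<0$, which gives the statement about odd degrees.

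Let $\xi\in H^2(\PP;\Q)$ be the Euler class of $\mathcal H^k_g(m)\to\PP$. By the Gysin sequence, $b(\mathcal H^k_g(m))$ is twice the dimension of the kernel of multiplication by $\xi$ on $H^*(\PP;\Q)$. Since $\dim\PP\leq N$, we have $\xi^{N+1}=0$. So the dimension of this kernel lies between $b(\PP)/(N+1)$ and $b(\PP)$.
\end{proof}

\begin{remark}
For $k\geq2$ the stratum contains the differentials that are powers of differentials of lower order. For each common divisor $d$ of $k$ and the $m_i$, the $d$-th powers form the open and closed substack $\PP^{k/d}_g(m/d)$. M\"obius inversion over $d$ therefore turns Theorem~\ref{thm:formula} into a closed formula for the locus of primitive differentials. Passing from $(k,m)$ to $(k/d,m/d)$ divides $k^N/(a_1\cdots a_n)$ by $d^{2g-2}$. So the terms with $d>1$ are negligible, and Theorem~\ref{thm:asy} also holds for the primitive locus.
\end{remark}

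\appendix

\section{Table of $\chi(\PP^k_g(m))$ in low genus}\label{sec:table}

\begin{center}
{\renewcommand{\arraystretch}{1.2}
\begin{tabular}{||c|c|c|r||c|c|c|r||}
\hline
$k$&$g$&$m$&$\chi$&$k$&$g$&$m$&$\chi$\\ \hline\hline
$1$&$1$&$(0)$&$-1/12$&$1$&$3$&$(1,1,1,1)$&$11/3$\\ \hline
$1$&$2$&$(2)$&$-1/40$&$1$&$4$&$(6)$&$-1169/720$\\ \hline
$1$&$2$&$(1,1)$&$1/30$&$1$&$5$&$(8)$&$-4671/88$\\ \hline
$1$&$3$&$(4)$&$-55/504$&$1$&$2$&$(4,-2)$&$-19/24$\\ \hline
$1$&$3$&$(3,1)$&$16/63$&$2$&$2$&$(4)$&$-1/40$\\ \hline
$1$&$3$&$(2,2)$&$15/56$&$2$&$2$&$(3,1)$&$0$\\ \hline
$1$&$3$&$(2,1,1)$&$-6/7$&$2$&$2$&$(1,1,1,1)$&$-1$\\ \hline
\end{tabular}}
\end{center}
\medskip

The values were computed from Theorem~\ref{thm:formula} and Corollary~\ref{cor:sign}. Those with $k=1$ can be compared with the tables in \cite{CMZ}.

The three values with $k=2$ can be checked directly. In genus two, the divisor of a holomorphic quadratic differential is the pullback of a divisor of degree two under the hyperelliptic map. So the stratum $(3,1)$ is empty, and the stratum $(4)$ equals $\PP^1_2(2)$. The stratum $(1,1,1,1)$ has rational Euler characteristic $4!\,\chi(\M_{0,8})/(2\cdot6!\cdot2!)=-1$.

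\begin{thebibliography}{99}

\bibitem{Ag} A.~Aggarwal, \emph{Large genus asymptotics for volumes of strata of abelian differentials}, J. Amer. Math. Soc. 33 (2020).

\bibitem{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. 6 (2019).

\bibitem{BN} L.~Battistella and N.~Nabijou, \emph{Euler characteristics of higher rank double ramification loci in genus one}, preprint (2025).

\bibitem{BS} A.~Bobenko and B.~Springborn, \emph{A discrete Laplace--Beltrami operator for simplicial surfaces}, Discrete Comput. Geom. 38 (2007).

\bibitem{BV1} M.~Borinsky and K.~Vogtmann, \emph{The Euler characteristic of $\Out(F_n)$}, Comment. Math. Helv. 95 (2020).

\bibitem{BV2} M.~Borinsky and K.~Vogtmann, \emph{The Euler characteristic of the moduli space of graphs}, Adv. Math. 432 (2023).

\bibitem{Br} K.~S.~Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra 24 (1982).

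\bibitem{BSSZ} A.~Buryak, S.~Shadrin, L.~Spitz and D.~Zvonkine, \emph{Integrals of $\psi$-classes over double ramification cycles}, Amer. J. Math. 137 (2015).

\bibitem{Ch} D.~Chen, \emph{Tautological ring of strata of differentials}, Manuscripta Math. 158 (2019).

\bibitem{CDGM} D.~Chen, P.~Devkota, S.~Grushevsky and M.~M\"oller, \emph{Non-trivial and non-tautological cohomology of strata of differentials}, arXiv:2602.22353.

\bibitem{CMS} M.~Costantini, M.~M\"oller and J.~Schwab, \emph{Chern classes of linear submanifolds with application to spaces of $k$-differentials and ball quotients}, preprint (2023).

\bibitem{CMZ} M.~Costantini, M.~M\"oller and J.~Zachhuber, \emph{The Chern classes and Euler characteristic of the moduli spaces of Abelian differentials}, Forum Math. Pi 10 (2022).

\bibitem{CSS} M.~Costantini, A.~Sauvaget and J.~Schmitt, \emph{Integrals of $\psi$-classes on twisted double ramification cycles and spaces of differentials}, preprint (2021).

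\bibitem{HZ} J.~Harer and D.~Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{Jo} D.~Joyce, \emph{Constructible functions on Artin stacks}, J. London Math. Soc. 74 (2006).

\bibitem{Ju} A.-A.~A.~Jucys, \emph{Symmetric polynomials and the center of the symmetric group ring}, Rep. Math. Phys. 5 (1974).

\bibitem{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem{LT} A.~Lascoux and J.-Y.~Thibon, \emph{Vertex operators and the class algebras of symmetric groups}, J. Math. Sci. 121 (2004).

\bibitem{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem{Mi} J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).

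\bibitem{OP} A.~Okounkov and R.~Pandharipande, \emph{Gromov--Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. 163 (2006).

\bibitem{Sc} E.~Schr\"oder, \emph{Bestimmung des infinit\"aren Werthes des Integrals $\int_0^1(u)_n\,\dd u$}, Z. Math. Phys. 25 (1880).

\bibitem{Ve} W.~A.~Veech, \emph{Flat surfaces}, Amer. J. Math. 115 (1993).

\end{thebibliography}

\end{document}
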